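\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{sett}[thm]{Setting}
\newtheorem{exe}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\mks}{\mathfrak{S}}
\newcommand{\mkst}{\mathfrak{S}^\star}
\newcommand{\mkf}{\mathfrak{S}_{<\aleph_0}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tu}{\bigtriangleup}
\newcommand{\sm}{\smallsetminus}

\begin{document}
\title{Near actions of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
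\subjclass[2020]{22E40, 20B07 (primary); 20F65, 22D55, 37A40, 57M07 (secondary)}

\begin{abstract}
In a near action of a group on a set, each element acts only up to a finite indeterminacy. Let $\Gamma$ be a lattice in a simple real or $p$-adic group of rank at least three, for instance $\SL_n(\Z)$ with $n\ge 4$. We prove that every near action of $\Gamma$ is induced by an action, after finitely many points have been added. This classifies the near actions of $\Gamma$, and the groups that are extensions of a finitary symmetric group by $\Gamma$.

The theorem also holds with coefficients in an arbitrary countable group. We deduce that for an infinite covering of a closed irreducible locally symmetric manifold of noncompact type and rank at least three, the fundamental group at infinity is the fundamental group itself. Both results fail in rank two.
\end{abstract}
\maketitle

\section{Introduction}

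\subsection{Foreword}
Suppose that the generators of a group are given as permutations of an infinite set, and that each relation holds at all points but finitely many. Can these errors be repaired? This is the central question of Cornulier's theory of near actions \cite{Co}. He found irreparable examples for $\Z^2$ and for surface groups, and the finitely generated groups for which he could always repair the errors are virtually free. We show that the errors can always be repaired for lattices of rank at least three. We know of no earlier finitely generated one-ended group with this property.

\subsection{Near actions and realizability}
We use the terminology of \cite{Co}. A \emph{near bijection} $X\to X'$ is a bijection from a cofinite subset of $X$ onto a cofinite subset of $X'$, two of them being identified when they agree at all but finitely many points. Those from $X$ to itself form a group $\mkst(X)$. A \emph{near action} of $\Gamma$ on $X$ is a homomorphism $\Gamma\to\mkst(X)$, and a \emph{near isomorphism} of near $\Gamma$-sets is a near bijection intertwining the near actions. The \emph{index} of a near bijection is the number of points missing from its range minus the number missing from its domain; \emph{balanced} means of index zero.

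A near $\Gamma$-set $X$ is \emph{realizable} if the near action comes from an action on $X$, and \emph{finitely stably realizable} if $X\sqcup F$ is realizable for some finite set $F$. The latter holds if and only if $X$ is near isomorphic to a $\Gamma$-set. If $\Gamma$ is finitely generated, $X$ has \emph{finite type} when representatives of the generators define a graph with finitely many components.

\subsection{Near actions of lattices}
\begin{sett}\label{setting}
The group $G$ is either a connected simple real Lie group with finite center, or the group of $\K$-points of a simply connected almost simple algebraic group over a finite extension $\K$ of $\Q_p$. In the first case we put $\K=\R$. We assume that the $\K$-rank of $G$ is at least $3$, and $\Gamma$ is a lattice in $G$.
\end{sett}

\begin{thm}\label{main}
In Setting \ref{setting}, every near action of $\Gamma$ is finitely stably realizable.
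\end{thm}

The lattice need not be cocompact, and nothing is assumed about stabilizers. Thus the theorem covers $\SL_n(\Z)$ for $n\ge4$, $\mathrm{Sp}_{2g}(\Z)$ for $g\ge3$, and their subgroups of finite index. It leads to a complete classification. For $n\in\Z$, write $X+n$ for $X$ with $n$ points added, or $-n$ points removed.

\begin{cor}\label{classif}
Every near $\Gamma$-set of finite type is balanceably near isomorphic to $X_0+n$, where $X_0$ is a $\Gamma$-set with finitely many orbits, all infinite. The isomorphism class of $X_0$ and the integer $n$ are uniquely determined, and the near action is realizable if and only if $n\ge0$.
\end{cor}

Let $\mkf(X)$ be the group of finitely supported permutations of $X$.

\begin{cor}\label{exten}
Let $X$ be infinite and let $1\to\mkf(X)\to E\to\Gamma\to1$ be exact. Then there are a finite set $F$ and an action of $\Gamma$ on $X\sqcup F$ such that $E$ is isomorphic to the pointwise stabilizer of $F$ in $\mkf(X\sqcup F)\rtimes\Gamma$.
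\end{cor}

\subsection{Coefficients and the fundamental group at infinity}
Let $\Pi$ be a countable group. The above definitions make sense for sets with a free right action of $\Pi$, if we require subsets to be $\Pi$-invariant and maps to be $\Pi$-equivariant, and count $\Pi$-orbits instead of points. We then speak of (near) $\Gamma$-sets \emph{over $\Pi$}. Theorem \ref{main} is the case $\Pi=\{1\}$ of the following.

\begin{thm}\label{mainpi}
In Setting \ref{setting}, every near $\Gamma$-set over $\Pi$ is near isomorphic to a $\Gamma$-set over $\Pi$.
\end{thm}

This has a topological consequence, of the same form as the Lefschetz hyperplane theorem.

\begin{cor}\label{piinfty}
Let $M$ be a connected infinite-sheeted covering of a finite simplicial complex with fundamental group $\Gamma$, and let $C\subseteq M$ be a finite subcomplex. Then $M\sm C$ has a single unbounded component $N$, and
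\begin{enumerate}
\item the homomorphism $\pi_1(N)\to\pi_1(M)$ is surjective;
\item there is a compact set $C'$ such that every loop in $M\sm C'$ that is null-homotopic in $M$ is null-homotopic in $N$.
\end{enumerate}
\end{cor}

So the fundamental group at infinity of $M$ is stable, and equal to $\pi_1(M)$. This applies to $M=\Lambda\backslash\mathcal X$, where $\mathcal X$ is an irreducible symmetric space of noncompact type and rank at least $3$, and $\Lambda$ is any subgroup of infinite index in a torsion-free cocompact lattice of $\mathrm{Isom}(\mathcal X)^\circ$. The subgroup $\Lambda$ need not be finitely generated.

In rank two, Theorem \ref{main} fails for $\SL_3(\Q_p)$, and Theorem \ref{mainpi} and Corollary \ref{piinfty} also fail for $\SO_0(2,n)$; see \S\ref{s_two}. We do not know whether Theorem \ref{main} holds for $\SL_3(\Z)$.

\subsection{Outline and guidelines}
The group $\Pi$ plays a passive role and can be taken trivial on a first reading.

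\S\ref{s_hist} discusses earlier work, and \S\ref{s_kaz} contains the facts that only need Property (T). In \S\ref{s_ind} we induce the near action to a near action of $G$ on an infinite measure space, where ``finite'' now means ``of finite measure''. In \S\ref{s_esc} we show that large elements of $G$ send points to infinity at an exponential rate.

The main step is \S\ref{s_levi}. A large element $a$ of a split torus acts dissipatively, off a set of finite measure. Its centralizer therefore has two genuine actions, one on the future germs of the orbits of $a$ and one on their past germs. When the centralizer has a normal Kazhdan subgroup, these actions are conjugate. We cut each orbit into two half-orbits and reconnect these by the conjugacy, which realizes the near action of the centralizer.

In \S\ref{s_glue}, two such realizations are glued into an action of $G$, and \S\ref{s_desc} goes back to $\Gamma$. The corollaries are proved in \S\ref{s_app}.

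\section{Historical remarks}\label{s_hist}

We first list the closest results.

\begin{enumerate}
\item Cornulier \cite[\S9]{Co} proved that a one-ended, near free near action of $\Z^d$ is near isomorphic to the simply transitive action when $d\ge3$, but not always when $d=2$. Our threshold is the same. However, $\Z^d$ does not satisfy Theorem \ref{main}, because it has $\Z^2$ as a quotient.

\item Property (T) implies Property FW: a subset of a $\Gamma$-set that each element changes by finitely many points differs from an invariant subset by finitely many points. This is a vanishing statement in degree one, and it gives the uniqueness of realizations. Their existence is a non-abelian problem in degree two. On the linear side, Bader and Sauer \cite{BS}, and then Bader, Bader, Bader and Sauer \cite{BBBS}, proved vanishing of cohomology below the rank, for unitary and $L^p$ coefficients without invariant vectors. The plan of inducing to $G$ and working with Levi subgroups is theirs.

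\item Approximate actions on \emph{finite} sets, with a small proportion of errors, are the subject of permutation stability. Becker and Chapman \cite{BC} treated uniform approximate actions of $\SL_n(\Z)$ for $n\ge3$. Thom \cite{Th} recently proved flexible stability of $\SL_n(\Z)$ for $n\ge6$ and of $\mathrm{Sp}_{2g}(\Z)$ for $g\ge5$, using bounded generation. These results do not apply to near actions: by Lemma \ref{nonamen}, the sets that we must handle have no finite subsets with relatively small boundary. Branched coverings of closed locally symmetric manifolds were studied in this spirit by Fr\k{a}czyk and Lowe \cite{FL}, in the octonionic hyperbolic case.
\end{enumerate}

Several of our tools are also borrowed. Defining an action as a limit of conjugates is a device used for finite groups in \cite[\S9]{Co}; it is analogous to the wave operators of scattering theory. Property (T) is applied to the graph of an almost equivariant map in \cite{BL,KT}. The transfer of spectral bounds from a group to a lattice is as in \cite{GN}. In \S\ref{s_glue} we use Popa's spectral gap argument \cite{Po}, and in \S\ref{s_desc} the doubling trick from his cocycle superrigidity theorem (see \cite{Fu}).

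\section{Near actions of Kazhdan groups}\label{s_kaz}

From now on $\Pi$ is fixed. Subsets are $\Pi$-invariant and maps are $\Pi$-equivariant. Cardinals, orbits, functions, measures and means always refer to the quotient by $\Pi$. For the general theory of Property (T), see \cite{BHV}.

\subsection{A reduction}\label{s_red}
Let $\Gamma$ be finitely presented with Property (T), and let $X$ be a near $\Gamma$-set over $\Pi$. The index defines a homomorphism $\Gamma\to\Z$, which must vanish. So each generator $s$ is represented by a permutation $\tilde s$ of $X$. The free group $\mathbf F$ on the generators thus acts on $X$, and each relator has finite support.

All but finitely many $\mathbf F$-orbits avoid these supports, and $\Gamma$ acts on their union. To prove Theorem \ref{mainpi} we can discard this union, as well as the finite orbits among the remaining ones. \emph{We therefore assume that $X$ is nonempty and countable, and that all $\mathbf F$-orbits are infinite.} For $\gamma\in\Gamma$, let $\tilde\gamma$ be the permutation given by a shortest word for $\gamma$.

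\begin{lem}\label{nonamen}
There is no $\mathbf F$-invariant mean on $X$.
\end{lem}
\begin{proof}
Let $\mathcal L=\sum_s(2-s-s^{-1})$. By Ozawa's theorem \cite{Oz}, there are $\eps>0$ and finitely many $\xi_k\in\R\Gamma$ such that $\mathcal L^2-\eps\mathcal L=\sum\xi_k^*\xi_k$ in $\R\Gamma$. Lift the $\xi_k$ to $\R\mathbf F$. On $\ell^2(X)$, the same identity then holds up to an operator $R$ of finite rank. The left side is negative definite on the spectral subspace of $\mathcal L$ for the open interval $(0,\eps)$. So this subspace meets $\ker R$ trivially, and has finite dimension. Also $\ker\mathcal L=0$, as the orbits are infinite. Hence $\mathcal L$ is invertible, and $\ell^2(X)$ has no almost invariant vectors, which is equivalent to the claim.
\end{proof}

\subsection{Bundles}\label{s_bun}
A \emph{bundle} over a standard probability space $\Omega$ is a Borel family $Z=(Z_\omega)$ of countable free $\Pi$-sets. Concretely, it is a $\Pi$-invariant Borel subset of $\Omega\times\N\times\Pi$. It has the measure $\mu(E)=\int|E_\omega|\,d\omega$, and we neglect null sets. An \emph{automorphism} is a Borel fiberwise bijection covering a measure-preserving automorphism of $\Omega$; it preserves $\mu$. Groups always act on bundles by automorphisms.

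We write $u\sim v$ when two maps agree off a set of finite measure. An \emph{isomorphism} of bundles is a Borel fiberwise bijection covering the identity. A \emph{near isomorphism} is an isomorphism between the complements of two sets of finite measure.

The graph of an isomorphism between subsets of $Z$ and $Z'$ is a subset of
\[Z*Z'=(Z\times_\Omega Z')/\Pi,\]
which again has the fiberwise counting measure. Suppose that a group acts on $Z$ and $Z'$, covering the same action on $\Omega$. Let $B$ be the graph of a near isomorphism, and let $f\in1_B+L^2(Z*Z')$ be an invariant real function. Then $\{f>1/2\}$ is invariant and differs from $B$ by a set of finite measure. Delete its points that have the same projection to $Z$, or to $Z'$, as another one. What remains is the graph of an equivariant isomorphism between the complements of two invariant sets of finite measure, and it still differs from $B$ by a set of finite measure. We call this \emph{rounding} $f$.

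The next lemma needs no integrability assumption.

\begin{lem}\label{fw}
Let a countable group $\Gamma$ with Property (T) act on bundles $Z,Z'$, covering the same action on $\Omega$. Let $j_\omega:Z_\omega\to Z'_\omega$ be a Borel family of near bijections, with $j_{\gamma\omega}\circ\gamma=\gamma\circ j_\omega$ as near bijections. Then the $j_\omega$ are represented by an equivariant isomorphism between the complements of two invariant sets with finite fibers.
\end{lem}
\begin{proof}
Let $B$ be the graph of a Borel family of representatives, and let $\mathcal B_\omega$ be the countable set of subsets $C\subseteq(Z*Z')_\omega$ with $C\tu B_\omega$ finite. The family $(\mathcal B_\omega)$ is invariant. For $\eps>0$, the kernel $\exp(-\eps|C\tu C'|)$ is positive definite, and so defines unit vectors $e_C$ in an equivariant field of Hilbert spaces. The section $\omega\mapsto e_{B_\omega}$ is almost invariant as $\eps\to0$. So its $L^2$-distance to some invariant section $\xi_\eps$ tends to $0$.

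The set $\mathcal C_\omega=\{C\in\mathcal B_\omega:\|e_C-\xi_\eps(\omega)\|<1/2\}$ depends equivariantly on $\omega$, and any two of its elements satisfy $|C\tu C'|<\eps^{-1}\log2$. It is nonempty on an invariant subset of $\Omega$ whose measure tends to $1$. For each $\omega$, use the first $\eps\in\{1,1/2,1/3,\dots\}$ for which it is nonempty, and let $f_\omega\in1_{B_\omega}+\ell^2$ be the circumcenter of the functions $1_C$, $C\in\mathcal C_\omega$. Then $f$ is invariant, and we round it in each fiber.
\end{proof}

When $\Omega$ is a point, this says that a near isomorphism of $\Gamma$-sets comes from an equivariant bijection between cofinite invariant subsets.

\section{Induced near actions}\label{s_ind}

\subsection{The ambient group}
Let $G,\Gamma$ be as in Setting \ref{setting}, and let $X$ be as in \S\ref{s_red}. Fix a maximal split torus $A$ (connected in the real case) and a set $I$ of simple roots. For $J\subseteq I$, let $L_J\supseteq A$ be the standard Levi subgroup. Let $S_J$ be its normal subgroup generated by the root groups $U_{\pm i}$, $i\in J$. For $i\in I$, let $A_i\subseteq A$ be the one-dimensional split torus that is central in $L_{I\sm\{i\}}$.

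Choose a norm on the Lie algebra for which the root spaces are orthogonal, using the normalized absolute value of $\K$, and put
\[V(g)=\max_d\|\textstyle\bigwedge^d\Ad(g)\|.\]
Then $V(a^n)=V(a)^n$ for $a\in A$ and $n\ge1$. We use the following known facts.

\begin{enumerate}
\item[(G1)] The group $G$ has a cocompact lattice \cite{Bo,BH}. Lattices in $G$ are finitely presented and have Property (T). If $J$ is connected in the Dynkin diagram and $|J|\ge2$, then $S_J$ has Property (T).

\item[(G2)] There are a compact subgroup $\mathsf K$ of $G$ and a function $\xi$ on $G$, tending to $0$ at infinity, such that $|\langle\pi(g)v,w\rangle|\le\xi(g)\|v\|\|w\|$ for every unitary representation $\pi$ without nonzero invariant vectors and all $\mathsf K$-invariant $v,w$ \cite{Cw,Oh}.

\item[(G3)] For every compact $B\subseteq G$ there is $C$ such that, for all $g,h\in G$,
\[\vol(BgB)\le CV(g),\qquad \vol(B\cap g^{-1}Bh)\le C/V(g).\]
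These are the usual estimates in Cartan coordinates. For the second one, note that the set is included in a right translate of $BB^{-1}\cap g^{-1}BB^{-1}g$.

\item[(G4)] (Curtis--Tits theorem \cite[13.32]{Ti}, \cite{AM}.) As an abstract group, $G$ is the amalgam of the subgroups $L_J$, $|J|\le2$, along their inclusions.

\item[(G5)] If $\Gamma$ is not cocompact, then $G$ is real; let $|g|$ be the distance by which $g$ moves a base point of the symmetric space. The word length of $\gamma\in\Gamma$ is $O(1+|\gamma|)$ \cite{LMR}. The function $g\Gamma\mapsto\min_\gamma|g\gamma|$ is square-integrable on $G/\Gamma$ \cite[\S2]{Sh}. The Dehn function of $\Gamma$ is quadratic \cite[Theorem 1.1]{LY}.
\end{enumerate}

Fix a cocompact lattice $\Delta$ of $G$, with a finite presentation. We induce in two steps, first to $\Delta$ and then to $G$, so that the cusps of $G/\Gamma$ only appear in the first step.

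Choose Borel fundamental domains with $G=\bigsqcup_{\gamma\in\Gamma}F\gamma=\bigsqcup_{\delta\in\Delta}D\delta$. We take $D$ bounded, and $\vol(D)=1$. We take $F$ bounded if $\Gamma$ is cocompact, and otherwise such that each $f\in F$ minimizes $|\cdot|$ on $f\Gamma$. In both cases a bounded set meets only finitely many $F\gamma$. Give $F$ the normalized Haar measure $\nu$. The actions of $G$ on $F$ and $D$, and the cocycles $\alpha:G\times F\to\Gamma$ and $\beta:G\times D\to\Delta$, are defined by
\[gf=(g\cdot f)\,\alpha(g,f),\qquad gd=(g\cdot d)\,\beta(g,d).\]

\subsection{Induction to the cocompact lattice}
Let $Y_0=F\times X$, a bundle over $F$. For a generator $\delta$ of $\Delta$, define the automorphism
\[\tilde\delta(f,x)=\big(\delta\cdot f,\ \widetilde{\alpha(\delta,f)}\,x\big).\]
For arbitrary $\delta\in\Delta$, define $\tilde\delta$ by a shortest word.

\emph{Each relator of $\Delta$ acts on $Y_0$ with support of finite measure.} Indeed, it acts on the fiber over $f$ by a word $w_f\in\mathbf F$ that is trivial in $\Gamma$. The support of $w_f$ has cardinal at most a constant times the area of $w_f$. If $\Gamma$ is cocompact, only finitely many words occur. Otherwise, by (G5), $w_f$ has length $O(1+|f|)$ and area $O(1+|f|^2)$, which is integrable.

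Let $\mathcal A$ be the $C^*$-algebra on $L^2(Y_0)$ generated by $L^\infty(Y_0)$ and the unitary operators defined by the $\tilde\delta$. Let $\mathcal J$ be the closure of $\bigcup_K1_K\mathcal A1_K$, where $K$ ranges over sets of finite measure. It is an ideal with approximate unit $(1_K)$. So the norm of $T\in\mathcal A$ modulo $\mathcal J$ is
\begin{equation}\label{essnorm}
\inf_K\|(1-1_K)T(1-1_K)\|.
\end{equation}
Fix a faithful unital representation of $\mathcal A/\mathcal J$. It yields a unitary representation $\varrho$ of $\Delta$.

\begin{lem}\label{noinv}
The representation $\varrho$ has no nonzero invariant vector.
\end{lem}
\begin{proof}
An invariant unit vector would give a mean $m$ on the measure algebra of $Y_0$, invariant under the $\tilde\delta$ and vanishing on sets of finite measure. The group $\Delta$ has Property (T), and it is ergodic on $G/\Gamma$ by the Howe--Moore theorem. So $\nu$ is the only $\Delta$-invariant mean on $L^\infty(F)$ \cite[\S3.4]{BHV}, and $m(B\times X)=\nu(B)$ for all $B\subseteq F$.

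For bounded Borel $B\subseteq G$ and for $E\subseteq X$, define the finite sum
\[\bar m(B,E)=\sum_{\gamma\in\Gamma}m\big((B\gamma^{-1}\cap F)\times\tilde\gamma E\big).\]
It is finitely additive in each variable, and does not see finite changes of $E$. Reindexing the sum gives $\bar m(B,\tilde\gamma E)=\bar m(B\gamma,E)$. We also have $\bar m(\delta B,E)=\bar m(B,E)$ for each generator $\delta$ of $\Delta$. To see this, cut $B$ into finitely many sets $B_0\gamma$, where $B_0\subseteq F$ and $\alpha(\delta,\cdot)$ is constant on $B_0$; for such a set, the equality is the invariance of $m$.

It follows that $n(E)=\bar m(B,E)$ is the same for all bounded fundamental domains $B$ of the left action of $\Delta$ on $G$. If $B$ is one, so is $B\gamma$, and hence $n$ is $\mathbf F$-invariant. Since $n(X)=1/\vol(F)>0$, this contradicts Lemma \ref{nonamen}.
\end{proof}

\subsection{Induction to $G$}
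Let $Y=D\times Y_0$, a bundle over $\Omega=D\times F$ with constant fiber $X$. For $g\in G$, define
\[\tilde g(d,y)=\big(g\cdot d,\ \widetilde{\beta(g,d)}\,y\big).\]
These automorphisms cover the action $g(d,f)=(g\cdot d,\beta(g,d)\cdot f)$ of $G$ on $\Omega$. On the fiber over $(d,f)$, the map $\tilde g$ represents the near action of $\alpha(\beta(g,d),f)$.

Call \emph{cylinder} a set $D\times B$, where $B\subseteq Y_0$ has finite measure. Each $\beta(g,D)$ is finite, so $\tilde g\tilde h=\widetilde{gh}$ off a cylinder, for all $g,h\in G$.

\section{Escape to infinity}\label{s_esc}

\subsection{The measure of long excursions}
\begin{prop}\label{escape}
For every $\theta>0$ there is a compact set $C_\theta\subseteq G$ with the following property. For every finite $\mathcal G\subseteq G\sm C_\theta$, there are a cylinder $E_0$ and a constant $C$ such that, for every cylinder $E$, every $n\ge1$ and all $g_1,\dots,g_n\in\mathcal G$, the set
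\[\{y\in E:\ \tilde g_n\cdots\tilde g_1y\in E,\ \ \tilde g_k\cdots\tilde g_1y\notin E_0\text{ for }0<k<n\}\]
has measure at most
\[C\theta^n\,\frac{V(g_1)\cdots V(g_n)}{V(g_n\cdots g_1)}\,\mu(E).\]
\end{prop}
\begin{proof}
Let $\psi\ge0$ be a continuous, compactly supported, left $\mathsf K$-invariant function on $G$ with integral $1$. Let $B$ be a compact set including $(\mathrm{supp}\,\psi)D^{-1}$ and its inverse. Define an element of $\R\Delta$ by
\[T_g=\sum_{\delta\in\Delta}\Big(\int_{BgB}\int_G\psi(h^{-1}x\delta)\psi(x)\,dx\,dh\Big)\delta.\]
Its coefficients are non-negative, and are equal to $1$ on $\beta(g,D)\subseteq D^{-1}gD$.

Let $\pi$ be the representation of $G$ induced from $\varrho$. It has no nonzero invariant vector, by Lemma \ref{noinv}. A vector $v$ of $\varrho$ defines the $\mathsf K$-invariant vector $\hat v(x)=\sum_\delta\psi(x\delta)\varrho(\delta)v$ of $\pi$, of norm $O(\|v\|)$. Unfolding the integral over $G/\Delta$ gives
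\[\langle\varrho(T_g)v,w\rangle=\int_{BgB}\langle\pi(h)\hat v,\hat w\rangle\,dh.\]
By (G2) and (G3), we get $\|\varrho(T_g)\|<\theta V(g)$ for $g$ outside a compact set $C_\theta$. Let $\tilde T_g$ be the corresponding combination of the $\tilde\delta$, acting on $L^2(Y_0)$. By (\ref{essnorm}), there is $K\subseteq Y_0$ of finite measure such that $\|p\tilde T_gp\|\le\theta V(g)$ for all $g\in\mathcal G$, where $p=1-1_K$. Put $E_0=D\times K$.

Write $E=D\times H$. To $d\in D$ attach the itinerary $\delta_k=\beta(g_k,g_{k-1}\cdots g_1\cdot d)$, $1\le k\le n$. The points $d$ with a given itinerary satisfy $g_n\cdots g_1d\in D\delta_n\cdots\delta_1$. By (G3), they form a set of volume at most $C_1/V(g_n\cdots g_1)$. Summing over itineraries, we bound the measure in question by
\[\frac{C_1}{V(g_n\cdots g_1)}\,\big\langle\tilde T_{g_n}\,p\,\tilde T_{g_{n-1}}\,p\cdots p\,\tilde T_{g_1}1_H,\ 1_H\big\rangle.\]
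Each inner factor $p\tilde T_{g_k}p$ has norm at most $\theta V(g_k)$, and the two outer factors only affect the constant.
\end{proof}

\subsection{An isoperimetric inequality}
\begin{prop}\label{free}
For every $k\in I$ there are $b_1,b_2\in S_{\{k\}}$ and a cylinder $E'$ such that
\[\mu(E\cap\tilde b_1E)+\mu(E\cap\tilde b_2E)\le\mu(E)\]
for every $E\subseteq Y\sm E'$ of finite measure.
\end{prop}
\begin{proof}
An $\mathfrak{sl}_2$-triple attached to the root $k$ gives a nontrivial rational homomorphism $\iota:\SL_2(\K)\to\Ad(S_{\{k\}})$. By the Cartan decomposition of $\SL_2(\K)$, there is $e>0$ such that $V(g)$ is comparable to $\|m\|^e$ whenever $\Ad(g)=\iota(m)$.

Let $m_1=\mathrm{diag}(s,s^{-1})$ and $m_2=um_1u^{-1}$, where $u\in\SL_2(\K)$ is fixed and has no zero entry. As $s\to\infty$, the four matrices $s^{-1}m_r^{\pm1}$ tend to projections of rank one. The product of two of these projections is nonzero, unless they come from mutually inverse matrices. By ping-pong on small cones around their images, there is $c>0$ such that, for large $s$, every reduced word of length $n$ in $m_1,m_2$ has norm at least $(c|s|)^n$. Choose $b_r\in S_{\{k\}}$ with $\Ad(b_r)=\iota(m_r)$. There is then $c'>0$, independent of large $s$, such that
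\[V(g_n\cdots g_1)\ge c'^{\,n}V(g_1)\cdots V(g_n)\]
for every reduced word $g_n\cdots g_1$ in $b_1,b_2$. Take $\theta=c'/4$, and $s$ so large that Proposition \ref{escape} applies to $\mathcal G=\{b_1^{\pm1},b_2^{\pm1}\}$. Let $E'$ be a cylinder including $E_0$, off which $\widetilde{b_r^{-1}}=\tilde b_r^{-1}$.

By monotone convergence, we can assume that $E$ lies in a cylinder. Consider the graph on $E$ with an edge from $y$ to $\tilde b_ry$ whenever both points are in $E$. The number of non-backtracking paths of length $n$ starting from $y$ has integral $O(3^n4^{-n})$ over $E$. So almost every component is a finite tree, and has fewer edges than vertices. Since the $\tilde b_r$ preserve $\mu$, integration gives the inequality.
\end{proof}

\section{Realizability for Levi subgroups}\label{s_levi}

The Dynkin diagram is a tree with at least three vertices. Fix two distinct leaves $i,j$, a third vertex $k$, and $b_1,b_2\in S_{\{k\}}$ as in Proposition \ref{free}. In this section $L=L_{I\sm\{i\}}$ and $S=S_{I\sm\{i\}}$. Thus $S$ is normal in $L$, has Property (T), and contains $b_1,b_2$.

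\begin{prop}\label{levi}
There are a bundle $Y^\circ$ over $\Omega$, an action $W$ of $L$ on $Y^\circ$ covering its action on $\Omega$, and a near isomorphism $\Theta:Y\to Y^\circ$, such that $\Theta\tilde l\sim W(l)\Theta$ for all $l\in L$. Moreover:
\begin{enumerate}
\item the representation of $L$ on $L^2(Y^\circ)$ is continuous;
\item some $a\in A_i$ has no nonzero invariant vector in $L^2(Y^\circ)$;
\item $\|v\|\le\sum_{r=1,2}\|W(b_r)v-v\|$ for all $v\in L^2(Y^\circ)$.
\end{enumerate}
\end{prop}

\subsection{The future and past actions}
Choose $a\in A_i\sm C_{1/2}$ and put $\tau=\tilde a$. Let $E_0=D\times K$ be given by Proposition \ref{escape} for $\mathcal G=\{a\}$, with $K$ enlarged to include the supports of the relators of $\Delta$. For every cylinder $E$ and every $n\ge1$,
\begin{equation}\label{return}
\mu\{y\in E:\ \tau^ny\in E,\ \ \tau^my\notin E_0\text{ for }0<m<n\}\le C2^{-n}\mu(E).
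\end{equation}
Call \emph{hull} of $E$ the union of the segments of $\tau$-orbits with both endpoints in $E$. By (\ref{return}), applied to first returns, the hull of a cylinder including $E_0$ has finite measure.

Consider the Hopf decomposition of $\tau$. In the conservative part, the orbits that meet $E_0$ lie in its hull. Those that avoid $E_0$ form a null set, by (\ref{return}) and the Borel--Cantelli lemma. So the dissipative part, which we call $Y^\circ$, has a complement of finite measure. Let $Q=Y^\circ/\langle\tau\rangle$, with the measure of a fundamental domain, also written $\mu$. Almost every orbit $q\in Q$ visits a given set of finite measure only finitely often.

For $l\in L$, the maps $\tilde l$ and $\tau$ commute off a cylinder. So for almost every $y\in Y^\circ$, the points
\[W^+(l)y=\tau^{-n}\tilde l\tau^ny,\qquad W^-(l)y=\tau^n\tilde l\tau^{-n}y\]
do not depend on $n$ for large $n$, and belong to $Y^\circ$. Since $\tau^{\pm n}y$ eventually avoids the set where $\tilde l\,\tilde l'\ne\widetilde{ll'}$, both $W^+$ and $W^-$ are actions of $L$. They cover its action on $\Omega$, and $W^\pm(a)=\tau$. In particular $L$ acts in two ways on $Q$.

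We take $W=W^+$, so that (2) holds. These actions depend measurably on $l$, and measurable isometric actions of $L$ on separable Hilbert spaces are continuous. This gives (1), as well as the continuity of the affine action used below.

Let $E\subseteq Y^\circ$ have finite measure. Apply Proposition \ref{free} to $\tau^{\pm n}E\sm E'$ and let $n\to\infty$. We obtain, for each sign,
\begin{equation}\label{iso}
\mu(E)\le\sum_{r=1,2}\mu\big(W^\pm(b_r)E\sm E\big).
\end{equation}
The same holds for $E\subseteq Q$ of finite measure: apply (\ref{iso}) to the part of its preimage that lies in $n$ consecutive translates of a fundamental domain, divide by $n$, and let $n\to\infty$. Integrating over level sets, we get
\begin{equation}\label{poinc}
2\|f\|_1\le\sum_{r=1,2}\|f\circ W^\pm(b_r)-f\|_1
\end{equation}
for every real function $f$ on $Y^\circ$ or $Q$ whose level sets $\{|f|>\eps\}$, $\eps>0$, have finite measure. Taking $f=|v|^2$ gives (3).

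\begin{lem}\label{conj}
There is an isomorphism $h:Y^\circ\to Y^\circ$ with $hW^-(l)=W^+(l)h$ for all $l\in L$, such that the set $P$ of orbits $q\in Q$ on which $h$ is not the identity has finite measure.
\end{lem}
\begin{proof}
Let $L$ act by $W^-\times W^+$ on $R=(Y^\circ*Y^\circ)/\langle\tau\rangle$, and let $B\subseteq R$ be the diagonal. The maps $W^-(l)$ and $W^+(l)$ agree on every orbit that avoids a certain cylinder, so $lB\tu B$ has finite measure. Hence $L$ acts isometrically on $1_B+L^2(R)$, and $S$ fixes a point $f$.

By (\ref{poinc}), neither action of $S$ on $Q$ has an invariant set of finite positive measure. Taking norms along the fibers of $R\to Q$, we see that $S$ has no nonzero invariant vector in $L^2(R)$. So $f$ is unique, and is fixed by $L$. Now round $f$ as in \S\ref{s_bun}, working modulo $\tau$. The two exceptional subsets of $Q$ are invariant and have finite measure, so they are null.
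\end{proof}

\subsection{Where to cut the orbits}
The map $\Theta$ will be the identity on the future half of each orbit, and $h$ on the past half. The halves must be chosen so that the errors have finite measure.

The generators of $\Delta$ define a graph on $Y_0$. Let $E_m$ be the cylinder over the $m$-neighborhood of $K$ in this graph. Then $\mu(E_m)\le N^{m+1}$ for some $N$. For each $g\in G$ there is $c$ with $\tilde gE_m\subseteq E_{m+c}$ for all $m$. Each identity $\tilde g\tilde g'=\widetilde{gg'}$ holds off some $E_c$, because it only involves finitely many relations of $\Delta$.

Define the \emph{level} $\lambda(q)\in\N\cup\{\infty\}$ of $q\in Q$ as the least $m$ such that $q$ meets $E_m$. If it is finite, the \emph{origin} $o_q$ is the first point of $q$ in $E_{\lambda(q)}$. On orbits of infinite level, choose origins in any Borel way. Define the \emph{height} $t:Y^\circ\to\Z$ by $t(\tau^no_q)=n$. For $c\ge0$ and $\lambda(q)<\infty$, define the \emph{width}
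\[w_c(q)=1+\max\{|t(y)|:y\in q\cap E_{\lambda(q)+c}\}.\]
For $l\in L$, the functions $\sigma^\pm_l=t\circ W^\pm(l)-t$ are constant on orbits, and we view them as functions on $Q$.

\begin{lem}\label{height}
For every $l\in L$ there is $c\ge1$ such that, for each sign and almost every $q\in Q$, with $q'=W^\pm(l)q$:
\begin{enumerate}
\item $\lambda(q')\le\lambda(q)+c$ and $\lambda(q)\le\lambda(q')+c$;
\item if $\lambda(q)>c$, then $W^\pm(l)=\tilde l$ on $q$;
\item if $\lambda(q)<\infty$, then $W^\pm(l)y=\tilde ly$ for all $y\in q$ with $\pm t(y)\ge w_c(q)$, and $|\sigma_l^\pm(q)|\le w_c(q)+w_c(q')$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $c_0\ge1$ such that $\tilde l$ and $\widetilde{l^{-1}}$ commute with $\tau$ off $E_{c_0}$, and such that these three maps send each $E_m$ into $E_{m+c_0}$. Put $c=6c_0$. We have $W^+(l)y=\tilde ly$ if $y$ comes after all visits of its orbit to $E_{c_0}$, and $W^-(l)y=\tilde ly$ if no visit comes before $y$. This proves (2) and the first part of (3).

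Suppose that $\lambda(q)<\infty$. If $q$ avoids $E_{c_0}$, let $y=o_q$. Otherwise, let $y$ be the successor of the last visit to $E_{c_0}$ (for the sign $+$), or the first visit (for the sign $-$). In all cases,
\[y\in E_{\lambda(q)+2c_0},\qquad W^\pm(l)y=\tilde ly\in E_{\lambda(q)+3c_0}.\]
So $\lambda(q')\le\lambda(q)+3c_0$. The same argument for $l^{-1}$ gives $\lambda(q)\le\lambda(q')+3c_0$, whence (1). It follows that $W^\pm(l)y\in E_{\lambda(q')+c}$. Thus $|t(y)|\le w_c(q)$ and $|t(W^\pm(l)y)|\le w_c(q')$, which completes the proof of (3).
\end{proof}

Say that $P'\subseteq Q$ is \emph{localized} if there are $C,\kappa>0$ such that $\mu(P'\cap\{\lambda\ge m\})\le Ce^{-\kappa m}$ for all $m\ge0$. Each set $\{\lambda\le c\}$ is localized. This class of sets is stable under finite unions and, by Lemma \ref{height}(1), under the maps $W^\pm(l)$.

\begin{lem}\label{integr}
The functions $w_c$ and $\sigma^\pm_l$ are integrable on every localized set.
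\end{lem}
\begin{proof}
By Lemma \ref{height}(3), it is enough to treat $w_c$. Its integral over $\{\lambda=0\}$ is at most the measure of the hull of $E_c$, which is finite.

An orbit of level $m\ge1$ avoids $E_0$. If it has width $n+1$, it contains a point $y\in E_{m+c}$ with $\tau^ny\in E_{m+c}$. By (\ref{return}), there is thus $C'$ with
\[\mu\{\lambda=m,\ w_c>n\}\le C'2^{-n}N^m\qquad(m\ge1,\ n\ge0).\]
If $P'$ is localized and $0<\eps<1$, we deduce that
\[\mu\big(P'\cap\{\lambda=m,\ w_c>n\}\big)\le(Ce^{-\kappa m})^{1-\eps}(C'2^{-n}N^m)^\eps.\]
For small $\eps$, this is summable over $m$ and $n$.
\end{proof}

\begin{lem}\label{local}
The set $P$ of Lemma \ref{conj} is localized, and $\sigma=t\circ h-t$ is integrable on $Q$.
\end{lem}
\begin{proof}
Let $c$ be valid in Lemma \ref{height} for the four elements $b_r^{\pm1}$, and put $P_m=P\cap\{\lambda\ge m\}$. Let $m>2c$, $q\in P_m$ and $q'=W^+(b_r)q$. Then $\lambda(q')\ge m-c>c$, so $W^+(b_r^{-1})$ and $W^-(b_r^{-1})$ agree on $q'$. If $h$ were the identity on $q'$, it would therefore be the identity on $q$, by equivariance. Hence $W^+(b_r)P_m\subseteq P_{m-c}$. By (\ref{iso}),
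\[\mu(P_m)\le2\big(\mu(P_{m-c})-\mu(P_m)\big),\]
that is, $\mu(P_m)\le\frac23\mu(P_{m-c})$. So $P$ is localized.

Since $h$ commutes with $\tau$, the function $\sigma$ is defined on $Q$, and it vanishes off $P$. The equivariance of $h$ gives
\[\sigma\circ W^-(b_r)-\sigma=\sigma^+_{b_r}\circ h-\sigma^-_{b_r}.\]
The left side vanishes off $P\cup W^-(b_r)^{-1}P$. This set is localized and $h$-invariant, so the right side is integrable on it. By (\ref{poinc}), $\sigma$ is integrable.
\end{proof}

\subsection{Reconnecting the half-orbits}
\begin{proof}[End of the proof of Proposition \ref{levi}]
For $y\in Y^\circ$, define $\Theta(y)=y$ if $t(y)\ge0$, and $\Theta(y)=h(y)$ if $t(y)<0$. This map restricts to a bijection from the complement of $\{t<0\le t\circ h\}$ onto the complement of $\{t<0\le t\circ h^{-1}\}$. Both sets have measure at most $\|\sigma\|_1$. As $Y\sm Y^\circ$ has finite measure, $\Theta$ defines a near isomorphism $Y\to Y^\circ$.

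Fix $l\in L$, let $c$ be as in Lemma \ref{height}, and consider the localized set
\[P'=P\cup W^+(l)^{-1}P\cup\{\lambda\le c\}.\]
If $q\notin P'$, then $\tilde l=W^+(l)$ on $q$, and $\Theta$ is the identity on $q$ and on $W^+(l)q$. So $\Theta\tilde l=W^+(l)\Theta$ on $q$.

Now let $q\in P'$, and put $u=w_c+|\sigma_l^+|+|\sigma_l^-|$. If $y\in q$ and $t(y)>u(q)$, then $\tilde ly=W^+(l)y$ has positive height, so $\Theta\tilde ly=W^+(l)y=W^+(l)\Theta y$. If $t(y)<-u(q)$, then $\tilde ly=W^-(l)y$ has negative height, so
\[\Theta\tilde ly=hW^-(l)y=W^+(l)hy=W^+(l)\Theta y.\]
The remaining points of $Y^\circ$ form a set of measure at most $\int_{P'}(2u+1)$, which is finite by Lemma \ref{integr}.
\end{proof}

\section{Realizability for the ambient group}\label{s_glue}

\begin{prop}\label{ambient}
The action $W$ of Proposition \ref{levi} extends to an action of $G$ on $Y^\circ$, covering its action on $\Omega$, such that $\Theta\tilde g\sim W(g)\Theta$ for all $g\in G$.
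\end{prop}
\begin{proof}
Apply Proposition \ref{levi} to the other leaf $j$. This gives an action $W'$ of $L'=L_{I\sm\{j\}}$ on a bundle $Y'$, and a near isomorphism $\Theta':Y\to Y'$. The group $M=L\cap L'$ contains $A$, $b_1$ and $b_2$. Let $B$ be the graph of $\Theta'\Theta^{-1}$. Then $M$ acts isometrically on $1_B+L^2(Y^\circ*Y')$.

Taking norms along the fibers over $Y^\circ$, we see that (2) and (3) of Proposition \ref{levi} also hold in $L^2(Y^\circ*Y')$. By (3), the affine map
\[\tfrac12+\tfrac18(b_1+b_1^{-1}+b_2+b_2^{-1})\]
is a strict contraction. It commutes with $a$, so its fixed point $f$ is fixed by $a$. By (2), $f$ is the only point fixed by $a$. As $a$ is central in $M$, it follows that $M$ fixes $f$. Round $f$; the two exceptional sets are null by (3). We obtain an $M$-equivariant isomorphism $Y^\circ\to Y'$ that agrees with $\Theta'\Theta^{-1}$ off a set of finite measure. So we can assume that $Y'=Y^\circ$, that $\Theta'=\Theta$, and that $W=W'$ on $M$.

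Each $L_J$ with $|J|\le2$ is included in $L$ or in $L'$, except for $L_{\{i,j\}}$. This last group is generated by $L_{\{j\}}\subseteq L$ and $L_{\{i\}}\subseteq L'$. Consider a word in these two subgroups that is trivial in $G$, and let $\phi$ be the automorphism of $Y^\circ$ that it defines through $W$ and $W'$. The same word in the maps $\tilde g$ is the identity off a cylinder, so the support of $\phi$ has finite measure.

Choose $a'\in A_k$ on which the root $k$ has absolute value different from $1$. It lies in both $L_{\{i\}}$ and $L_{\{j\}}$ and is central in them, so $W(a')$ preserves the support of $\phi$. The groups $U_k$ and $U_{-k}$ are contracted by $a'$ or by its inverse. By Proposition \ref{levi}(1) and Mautner's lemma \cite[\S1.4]{BHV}, they also preserve this support. So do $b_1,b_2\in S_{\{k\}}$, and the support is null by (3). Thus $\phi$ is the identity.

We now have compatible actions of all the $L_J$ with $|J|\le2$, and hence an action of $G$ by (G4). The required properties hold on these subgroups, which generate $G$.
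\end{proof}

\section{Descent to the lattice}\label{s_desc}

\subsection{A measurable family of realizations}
\begin{lem}\label{family}
There are a bundle $Z$ over a probability space $\Omega'$, an action of $\Gamma$ on $Z$, and a Borel family of near bijections $j_\omega:Z_\omega\to X$, such that $j_{\gamma\omega}\circ\gamma=\gamma\circ j_\omega$ for all $\gamma\in\Gamma$ and almost all $\omega$. We can arrange that $Z$ has no invariant subset of finite positive measure.
\end{lem}
\begin{proof}
On $\Sigma=D\times G$, consider the commuting measure-preserving actions
\[\delta(d,x)=(\delta\cdot d,\beta(\delta,d)x),\qquad\gamma(d,x)=(d,x\gamma^{-1})\]
of $\Delta$ and $\Gamma$. The quotient by $\Gamma$ is $\Omega$. The change of variables $(d,x)\mapsto(d\Delta,dx)$ turns the first action into the diagonal action on $G/\Delta\times G$. So it is free, with a fundamental domain of finite measure. Let $\Omega'=\Delta\backslash\Sigma$, with the normalized measure.

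Pull $Y^\circ$ back to $\Sigma$. By Proposition \ref{ambient}, $\Delta\times\Gamma$ acts on the result. For almost every $(d,f)\in\Omega$, the map $\Theta$ induces a near bijection $\Theta_{d,f}:X\to Y^\circ_{(d,f)}$. At the point $z=(d,f\gamma)$ of $\Sigma$, define $j_z=\gamma^{-1}\circ\Theta_{d,f}^{-1}$. Then $j_{\gamma'z}=\gamma'\circ j_z$ for all $\gamma'\in\Gamma$. For $\delta\in\Delta$, write $\delta(d,f)=(d',f')$ and $\alpha=\alpha(\beta(\delta,d),f)$. Then $\delta z=(d',f'\alpha\gamma)$ and $W(\delta)\circ\Theta_{d,f}=\Theta_{d',f'}\circ\alpha$, so $j_{\delta z}\circ W(\delta)=j_z$. Dividing by $\Delta$ gives $Z$ and the maps $j_\omega$.

Let $(Z_n)$ be an increasing sequence of invariant subsets of finite measure, whose union $Z_\infty$ includes every such subset up to a null set. It suffices to show that $Z_\infty$ has finite fibers, since we can then remove it. Suppose that the invariant set $\Omega''$ where its fibers are infinite is not null. Choose Borel representatives of the $j_\omega$. Let $p_n\in\ell^1(X)$ be the integral over $\Omega''$ of the uniform probability on $j_\omega((Z_n)_\omega)$, taken as zero when this set is empty. For almost every $\omega\in\Omega''$, the cardinal of this set tends to infinity. For each generator $s$, the cardinal of
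\[\tilde s\,j_\omega((Z_n)_\omega)\tu j_{s\omega}((Z_n)_{s\omega})\]
stays bounded. By dominated convergence, $\|\tilde sp_n-p_n\|_1\to0$, while $\|p_n\|_1$ tends to the measure of $\Omega''$. This contradicts Lemma \ref{nonamen}.
\end{proof}

\subsection{Removing the parameter}
\begin{proof}[Proof of Theorem \ref{mainpi}]
Take $Z$ as in Lemma \ref{family}, and let $\Gamma$ act diagonally on $\Omega'^{\,n}$. In the pull-back of $Z$ by a coordinate projection, every invariant subset with finite fibers is null. Indeed, we can assume that its fibers have bounded cardinal. Integrating its indicator function over the other coordinates then gives an invariant integrable function on $Z$, which must vanish.

Apply Lemma \ref{fw} over $\Omega'^{\,2}$ to the near bijections $j_{\omega'}^{-1}\circ j_\omega$. By the previous remark, we obtain an equivariant family of bijections $h_{\omega',\omega}:Z_\omega\to Z_{\omega'}$ that represent them. Over $\Omega'^{\,3}$, the set where $h_{\omega'',\omega'}h_{\omega',\omega}$ and $h_{\omega'',\omega}$ differ is invariant with finite fibers. So these maps are equal.

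Let $X'$ be the set of Borel sections $x$ of $Z$, modulo null sets, such that $h_{\omega',\omega}\,x(\omega)=x(\omega')$ for almost all $(\omega,\omega')$. It carries commuting actions of $\Gamma$ and $\Pi$. By the identity just proved and Fubini's theorem, for almost every $\omega$ the map
\[e_\omega:Z_\omega\to X',\qquad z\mapsto(\omega'\mapsto h_{\omega',\omega}\,z)\]
is a $\Pi$-equivariant bijection. Moreover $e_{\omega'}h_{\omega',\omega}=e_\omega$ and $e_{\gamma\omega}\circ\gamma=\gamma\circ e_\omega$ almost everywhere. So the near bijection $j=j_\omega\circ e_\omega^{-1}:X'\to X$ is the same for almost all $\omega$, and
\[j\circ\gamma=j_{\gamma\omega}\circ e_{\gamma\omega}^{-1}\circ\gamma=j_{\gamma\omega}\circ\gamma\circ e_\omega^{-1}=\gamma\circ j.\]
Thus $j$ is a near isomorphism from the $\Gamma$-set $X'$ to $X$.
\end{proof}

\section{Applications and examples}\label{s_app}

\subsection{Classification}
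\begin{proof}[Proof of Corollary \ref{classif}]
By Theorem \ref{main}, the given near $\Gamma$-set is near isomorphic to a $\Gamma$-set, which has finitely many orbits. Removing the finite orbits gives $X_0$, and the index of the near isomorphism gives $n$. By Lemma \ref{fw}, a near isomorphism between two $\Gamma$-sets without finite orbits comes from an equivariant bijection, and so has index zero. This proves uniqueness. If $n\ge0$, the near action is clearly realizable. Conversely, given a realization, $n$ is the cardinal of the union of its finite orbits.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exten}]
The automorphism group of $\mkf(X)$ is the symmetric group $\mks(X)$. Conjugation therefore defines a near action $\Gamma\to\mks(X)/\mkf(X)$. It identifies $E$ with the group of pairs $(u,\gamma)\in\mks(X)\times\Gamma$ such that $u$ represents $\gamma$. Realize the near action on $X\sqcup F$. The corresponding group of pairs for $X\sqcup F$ is $\mkf(X\sqcup F)\rtimes\Gamma$, and $E$ consists of the pairs that fix $F$ pointwise.
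\end{proof}

\subsection{Coverings near infinity}
\begin{proof}[Proof of Corollary \ref{piinfty}]
Let $B$ be the finite complex, with a base vertex. By Property FW, every connected infinite-sheeted covering of $B$ has one end. In particular $N$ is unique and has bounded complement.

Let $M'\to M$ be the covering attached to the image of $\pi_1(N)$. Then $N$ lifts homeomorphically to an unbounded open subset $N'$ of $M'$, with compact boundary. As $M'$ has one end, $M'\sm N'$ is bounded. So $N'$ is the whole preimage of $N$. Hence $M'=M$, which proves (1).

Let $\Pi=\pi_1(N)$, and let $\tilde N\to N$ be the universal covering. Let $X$ be the preimage in $\tilde N$ of the base vertex of $B$. A loop in $B$, or a homotopy of loops, lifts to $\tilde N$ from every point of $X$ outside finitely many $\Pi$-orbits. So $X$ is a near $\Gamma$-set over $\Pi$. By Theorem \ref{mainpi}, it is near isomorphic to a $\Gamma$-set $X'$ over $\Pi$.

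The $\Gamma$-set $X'/\Pi$ is then near isomorphic to the fiber of $M\to B$. By Lemma \ref{fw}, after removing finitely many $\Pi$-orbits from $X'$, this near isomorphism is an isomorphism of $\Gamma$-sets. Thus $X'$ defines a principal $\Pi$-bundle $\hat M\to M$. Transport the near isomorphism $X\to X'$ along a maximal tree of $B$. This gives an isomorphism between $\tilde N$ and $\hat M$ over the complement of a compact set $C'\supseteq M\sm N$. A loop in $M\sm C'$ that is null-homotopic in $M$ lifts to a loop in $\hat M$, and hence to a loop in $\tilde N$. This proves (2).
\end{proof}

\subsection{Rank two}\label{s_two}
\begin{exe}
Let $\Gamma$ be a torsion-free lattice in $\SL_3(\Q_p)$. It has one end, and it acts freely and cocompactly on the Bruhat--Tits building, which is contractible of dimension $2$. The indicator function of a chamber is the coboundary of a $1$-cochain with values in $\Z/2\Z$. This cochain defines a double covering of the building minus the open chamber. In an apartment containing the chamber, every circle around it has nontrivial monodromy, so the covering has one end.

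The preimage of a $\Gamma$-orbit of vertices is thus a one-ended near $\Gamma$-set, with a two-to-one near equivariant map to $\Gamma$. By \cite[\S7]{Co}, it is not even completable: no disjoint union with another near $\Gamma$-set is realizable. This is the analogue of Cornulier's double covering of $\Z^2$.
\end{exe}

\begin{exe}
For $n\ge3$, a diagonal quadratic form over $\Q(\sqrt2)$ gives a torsion-free cocompact lattice $\Gamma$ of $\SO_0(2,n)$ such that $\Lambda=\Gamma\cap\SO_0(2,n-1)$ is cocompact in $\SO_0(2,n-1)$. The quotient $M$ of the symmetric space of $\SO_0(2,n)$ by $\Lambda$ is a plane bundle over a closed aspherical manifold. Large circles in a fiber are null-homotopic in $M$, but not in the complement of the zero section. So Corollary \ref{piinfty} fails for $\Gamma$, and hence so does Theorem \ref{mainpi}.
\end{exe}

\begin{thebibliography}{BBBS}
\bibitem[AM]{AM} P. Abramenko, B. M\"uhlherr. Pr\'esentations de certaines BN-paires jumel\'ees comme sommes amalgam\'ees. C. R. Acad. Sci. Paris 325 (1997), 701--706.
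\bibitem[BBBS]{BBBS} S. Bader, S. Bader, U. Bader, R. Sauer. Fixed point properties and cohomology of Banach representations of arithmetic groups. arXiv:2609.24951.
\bibitem[BS]{BS} U. Bader, R. Sauer. Higher Kazhdan property and unitary cohomology of arithmetic groups. Preprint, 2023.
\bibitem[BC]{BC} O. Becker, M. Chapman. Stability of approximate group actions: uniform and probabilistic. J. Eur. Math. Soc. 25 (2023).
\bibitem[BL]{BL} O. Becker, A. Lubotzky. Group stability and Property (T). J. Funct. Anal. 278 (2020).
\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe, A. Valette. Kazhdan's Property (T). Cambridge Univ. Press, 2008.
\bibitem[Bo]{Bo} A. Borel. Compact Clifford--Klein forms of symmetric spaces. Topology 2 (1963), 111--122.
\bibitem[BH]{BH} A. Borel, G. Harder. Existence of discrete cocompact subgroups of reductive groups over local fields. J. Reine Angew. Math. 298 (1978), 53--64.
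\bibitem[Co]{Co} Y. Cornulier. Near actions. arXiv:1901.05065.
\bibitem[Cw]{Cw} M. Cowling. Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples. Lecture Notes in Math. 739, Springer, 1979, 132--178.
\bibitem[FL]{FL} M. Fr\k{a}czyk, B. Lowe. Minimal submanifolds and waists of locally symmetric spaces. Preprint, 2024.
\bibitem[Fu]{Fu} A. Furman. On Popa's cocycle superrigidity theorem. Int. Math. Res. Not. (2007).
\bibitem[GN]{GN} A. Gorodnik, A. Nevo. The ergodic theory of lattice subgroups. Ann. of Math. Studies 172, Princeton Univ. Press, 2010.
\bibitem[KT]{KT} G. Kun, A. Thom. Inapproximability of actions and Kazhdan's property (T). Preprint, 2019.
\bibitem[LY]{LY} E. Leuzinger, R. Young. Filling functions of arithmetic groups. Ann. of Math. 193 (2021), 733--792.
\bibitem[LMR]{LMR} A. Lubotzky, S. Mozes, M. S. Raghunathan. The word and Riemannian metrics on lattices of semisimple groups. Publ. Math. IH\'ES 91 (2000), 5--53.
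\bibitem[Oh]{Oh} H. Oh. Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants. Duke Math. J. 113 (2002), 133--192.
\bibitem[Oz]{Oz} N. Ozawa. Noncommutative real algebraic geometry of Kazhdan's property (T). J. Inst. Math. Jussieu 15 (2016), 85--90.
\bibitem[Po]{Po} S. Popa. On the superrigidity of malleable actions with spectral gap. J. Amer. Math. Soc. 21 (2008), 981--1000.
\bibitem[Sh]{Sh} Y. Shalom. Rigidity of commensurators and irreducible lattices. Invent. Math. 141 (2000), 1--54.
\bibitem[Th]{Th} A. Thom. Permutation stability of the integral special linear group and applications. arXiv:2612.24298.
\bibitem[Ti]{Ti} J. Tits. Buildings of spherical type and finite BN-pairs. Lecture Notes in Math. 386, Springer, 1974.
\end{thebibliography}
\end{document}
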